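\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{zam}{Remark}[section]
\newtheorem{cor}{Corollary}[section]

\newcommand{\dvo}{{\it Proof.}\ }
\newcommand{\edvo}{\hfill\rule{6pt}{6pt}\par\medskip}
\newcommand{\pt}[2]{\par\medskip{\bf #1.} {\it #2.}}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\cC}{{\cal C}}
\newcommand{\Sing}{\mathop{\rm Sing}}

\title{Coverings of the plane and complex reflection groups.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $B\subset\PP^2$ be an irreducible curve of degree $d$ with arbitrary
singularities. We prove that if the total Milnor number of $B$ is less than
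$d^2/2$, then the quotient of $\pi_1(\PP^2\setminus B)$ by the squares of
meridians is finite. The constant $1/2$ is sharp. This follows from a
finiteness theorem for the quotient by $m$-th powers of meridians, together
with an inequality bounding the number of meridians in that quotient.
Equality holds exactly for the curves induced from discriminants of finite
complex reflection groups. If the Milnor number equals $d^2/2$, every infinite
tower of coverings with ramification indices at most 2 comes from a complex
crystallographic reflection group. As applications we obtain a uniform proof
of the finiteness of Coxeter's quotients of braid groups, and a sharp lower
bound for the Milnor number of the discriminant curve of a generic covering
with A-D-E-singularities.
\end{abstract}

\section*{Introduction}

Let $B\subset\PP^2$ be an irreducible complex curve of degree $d$. The problem
of describing the finite coverings of the plane branched along $B$ goes back to
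Enriques and Zariski \cite{Z}. If $B$ has only nodes, then
$\pi_1(\PP^2\setminus B)$ is cyclic (Fulton \cite{F}, Deligne \cite{D}).
Nori \cite{No} extended this to curves with sufficiently few singularities.
For a curve with $n$ nodes and $c$ cusps his condition is $d^2>2n+6c$.
Zariski's sextic with six cusps on a conic shows that it cannot be weakened.
See \cite{Li} for a survey.

Outside Nori's range much attention has been given to one kind of covering,
the generic ones. Chisini's conjecture says that a generic covering of degree
$N\ge5$ by a non-singular surface is determined by $B$. It was proved for
$N\ge12$ in \cite{K1}, \cite{Ne}, and for linear projections in \cite{K2}.
V.S.~Kulikov and Vik.S.~Kulikov \cite{KK} carried the method of \cite{K1} over
to surfaces with A-D-E-singularities, and bounded the degree of a covering in
terms of the singularities of $B$.

In this paper we treat all coverings at once, fixing only a bound for the
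ramification indices. Let $\hat B\subset\CC^3$ be the cone over $B$. The group
$\pi_1(\CC^3\setminus\hat B)$ is an extension of $\pi_1(\PP^2\setminus B)$ by a
central cyclic group. Both groups are generated by {\it meridians}, i.e. by
small positive loops around the hypersurface, and the meridians form one
conjugacy class. For $m\ge2$ denote by $G_m$ and $\bar G_m$ respectively the
quotients of these two groups by the $m$-th powers of all meridians.
The finite coverings of $\PP^2$ by normal surfaces which are unramified outside
$B$, and whose ramification indices divide $m$, correspond to the subgroups of
finite index in $\bar G_m$.

A {\it complex crystallographic reflection group} is a discrete cocompact group
of holomorphic motions of a Hermitian affine space, generated by complex
reflections.

\begin{thm}\label{T1}
Let $B$ be an irreducible curve of degree $d$ with arbitrary singularities,
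and let $\mu$ be the sum of their Milnor numbers.

(i) If $\mu<d^2/2$, then $G_2$ is finite and contains at most
$d^2/(d^2-2\mu)$ meridians.

(ii) If $\mu=d^2/2$ and $\bar G_2$ has arbitrarily large finite quotients, then
$\bar G_2$ is an extension of a complex crystallographic reflection group by a
finite central subgroup.

(iii) Case (ii) occurs for every $d$ divisible by 6.
\end{thm}

An equisingular family of curves with A-D-E-singularities has expected
dimension $d(d+3)/2-\mu$. So, up to a term linear in $d$, part (i) covers the
whole range where this dimension is positive.

Theorem \ref{T1} follows from more precise statements, valid for every $m$.
The fixed hyperplane of a complex reflection is called its {\it mirror}.
We call a point $p\in\Sing B$ {\it $m$-simple} if the germ of $(\PP^2,B)$ at
$p$ is isomorphic to the germ at the origin of $\CC^2/W_p$ with its branch
curve, where $W_p\subset GL(2,\CC)$ is a finite reflection group in which the
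pointwise stabilizer of every mirror has order $m$. The 2-simple points are
exactly the A-D-E-singularities. Define the {\it weight} of a singular point by
$$
\kappa_p=\frac{m^2M_p(M_p-1)}{|W_p|}\quad\mbox{if $p$ is $m$-simple},\qquad
\kappa_p=\sum_i\nu_i^2\quad\mbox{otherwise}.
$$
Here $M_p$ is the number of mirrors of $W_p$, and the $\nu_i$ are the
multiplicities of the proper transforms of $B$ at the centres of the blow-ups in
the minimal embedded resolution of $p$. Put
$$
\sigma_m=d^2-\sum_{p\in\Sing B}\kappa_p .
$$

\begin{thm}\label{T2}
If $\sigma_m>0$, then the group $G_m$ is finite, and the number $M$ of meridians
in it satisfies
$$
M\le\frac{d^2}{\sigma_m}\,. \eqno(1)
$$
\end{thm}

The curves for which the main inequality (1) is an equality can be found
explicitly. We say that a finite irreducible complex reflection group
$W\subset GL(V)$, $\dim V=r$, is {\it of type $m$} if it permutes its mirrors
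transitively and the pointwise stabilizer of a mirror has order $m$. Let
$f_1,\dots,f_r$ be its basic invariants, of degrees $d_1,\dots,d_r$. They
identify $V/W$ with $\CC^r$. The {\it discriminant} $\Delta$ is defined by
$\Delta(f_1,\dots,f_r)=\prod\alpha^m$, where $\alpha$ runs over the equations of
the mirrors. The space $V/W$ is stratified by the conjugacy classes of
stabilizers. Let $F=(F_1,\dots,F_r)$ be forms on $\CC^3$ of degrees $kd_i$, where
$k>0$ is rational and all $kd_i$ are integers. We call $F$ {\it admissible} if
the map $F:\CC^3\setminus0\to V/W$ is transversal to all strata. A general $F$
is admissible by Sard's theorem. Denote by $B_F$ the plane curve
$\Delta(F_1,\dots,F_r)=0$.

\begin{thm}\label{T3}
An irreducible curve $B$ satisfies $\sigma_m>0$ and $M\sigma_m=d^2$ if and only
if $B=B_F$ for a reflection group $W$ of type $m$ and an admissible $F$. Every
such curve $B_F$ is irreducible and has $G_m\simeq W$.
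\end{thm}

Thus one numerical condition on a plane curve singles out all Shephard--Todd
groups with irreducible discriminant. Among them are the Weyl groups of types
A, D, E, the groups $H_3$ and $H_4$, and the groups of Klein, Valentiner and
Mitchell. For given $W$ and $d$ the extremal curves form one irreducible
unirational family. For $W=S_N$ they include the branch curves of surfaces in
$\PP^3$, which were characterized by Zariski \cite{Z} ($N=3$) and Segre \cite{S}
through the position of their singular points. For dihedral groups they are
the curves of torus type; on the corresponding coverings see \cite{Tok},
\cite{CP}.

\begin{thm}\label{T4}
Let all singular points of $B$ be $m$-simple, and let $\sigma_m=0$. If
$\bar G_m$ has arbitrarily large finite quotients, then $m\in\{2,3,4,6\}$, and
$\bar G_m$ is an extension of an irreducible complex crystallographic reflection
group by a finite central subgroup. Meridians are mapped to reflections.
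\end{thm}

For a curve with $n$ nodes and $c$ cusps and for $m\le6$, the condition
$\sigma_m>0$ reads
$$
d^2>2n+\frac{m+6}{2}\,c . \eqno(2)
$$
For $m=6$ this is Nori's inequality. For the branch curve of a surface of degree
$N\ge3$ in $\PP^3$ it turns into $(m-2)(N-2)<4$. This is precisely the condition
under which, by Coxeter \cite{Co}, the quotient of the braid group $Br_N$ by the
$m$-th powers of its standard generators is finite. Coxeter checked the
finiteness case by case, and a topological explanation for $N=3$ was given by
Dlugie and Saffat \cite{DS}. Theorem \ref{T2} gives one argument for all $N$.

The results have the following limits. We do not classify the finite groups
which occur when (1) is strict. We do not know whether in Theorem \ref{T4} it is
enough to assume that $\bar G_m$ is infinite. The theorems say nothing when
$\sigma_m<0$.

The proof of Theorem \ref{T2} uses the covering of $\PP^2\setminus B$, a priori
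infinite, whose fibre is the set of meridians. It has a canonical section near
$B$, which gives a compact curve $R$ with $(R^2)\ge\sigma_m$. Nori's weak
Lefschetz theorem then shows that the covering is finite, and the Hodge index
theorem bounds its degree. Separating the branches of a curve inside an unfolded
neighbourhood is Nori's idea, and he also has a bound for the index. Our use of
the Hodge index theorem is modelled on \cite[4.5]{KK}. The gain over Nori's
condition comes from unfolding a simple point in its finite uniformizing chart
instead of blowing it up.

In $\S1$ the weights are compared with the Milnor numbers. In $\S2$ we construct
the curve $R$ and compute its self-intersection number. Theorems \ref{T2},
\ref{T3} and \ref{T4} are proved in $\S3$, $\S4$ and $\S5$. In $\S6$ we deduce
Theorem \ref{T1} and give the applications to braid groups and to generic
coverings.

\section{Weights of singular points.}

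\pt{1.1}{Simple points}
An $m$-simple point $p$ has a neighbourhood $U_p=\BB/W_p$, where
$\BB\subset\CC^2$ is an invariant ball. Since $\BB$ is simply connected, $W_p$
is the quotient of $\pi_1(U_p\setminus B)$ by the $m$-th powers of meridians.
The meridians in $W_p$ correspond bijectively to the mirrors. To a mirror $\ell$
corresponds a generator $\tau_\ell$ of its pointwise stabilizer. In particular,
$\kappa_p$ depends only on $m$ and on the germ of $B$.

The discriminants of the reflection groups of rank two are listed in \cite{Ba}.
For $m=2$ the list is as follows, in the notation of Shephard and Todd (the
symbols $G_{12}$, $G_{13}$, $G_{22}$ in the table denote their groups).
$$
\begin{array}{c|c|c|c|c}
p& W_p&|W_p|&M_p&\kappa_p\\ \hline
A_k&G(k+1,k+1,2)&2k+2&k+1&2k\\
D_k&G(2k-4,k-2,2)&8(k-2)&2k-2&2k-1+\frac1{k-2}\\
E_6&G_{12}&48&12&11\\
E_7&G_{13}&96&18&51/4\\
E_8&G_{22}&240&30&29/2
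\end{array}
$$

A node is $m$-simple for every $m$, with $W_p=(\ZZ/m)^2$ and $\kappa_p=2$.
It is the only $m$-simple point with abelian $W_p$. An ordinary cusp is
$m$-simple for $m=2,3,4,5$, with
$$
(|W_p|,M_p)=(6,3),\ (24,4),\ (96,6),\ (600,12).
$$
For $m\ge6$ it is not $m$-simple, and its weight is $4+1+1$. Hence
$$
\kappa_p=\frac{m+6}2\qquad\mbox{for a cusp and $2\le m\le6$}. \eqno(1.1)
$$

\pt{1.2}{Comparison with the Milnor number}

\begin{lem}\label{L1}
For $m=2$ we have $\kappa_p\le2\mu_p$ at every singular point, with equality
only for the points $A_k$.
\end{lem}

\dvo For A-D-E-points this is seen from the table. Let $p$ be any other point,
of multiplicity $\nu=\nu_1$ and with $\beta$ branches. Then either $\nu\ge4$, or
$\nu=3$ and there is an infinitely near triple point \cite[II.8]{BPV}. Milnor's
formula $\mu_p=\sum\nu_i(\nu_i-1)-\beta+1$ gives
$$
2\mu_p-\kappa_p=\sum_{\nu_i\ge3}\nu_i(\nu_i-2)-t-2\beta+2, \eqno(1.2)
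$$
where $t$ is the number of centres with $\nu_i=1$.

Each such centre lies on a single branch. Let $t_b$ of them lie on a branch $b$
of multiplicity $\nu(b)$. A non-singular branch always meets the exceptional
divisor transversally at a non-singular point of that divisor, so $t_b=0$ for
it. Let $b$ be singular, and consider the first centre on $b$ with $\nu_i=1$.
There the proper transform is non-singular. It meets at most two exceptional
curves, each with intersection number at most $\nu(b)$. If $e$ is the largest of
these numbers, then $e$ further blow-ups produce normal crossings. So
$t_b\le\nu(b)$.

In both cases $t_b+2\le2\nu(b)$. Summing over the branches, we get
$t+2\beta\le2\nu$. The sum in (1.2) is at least $\nu(\nu-2)\ge2\nu$ if
$\nu\ge4$, and at least $3+3=2\nu$ if $\nu=3$. Thus $2\mu_p-\kappa_p\ge2$. \edvo

\section{The covering formed by meridians.}

In this section $Q$ is any quotient of $G_m$, finite or not, and $\cC\subset Q$
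is the conjugacy class of meridians. We write ``simple'' for ``$m$-simple''.

\pt{2.1}{The covering and its canonical section}
For every base point in $\CC^3\setminus\hat B$ take the set of meridians in the
corresponding quotient $Q$ of the fundamental group. These sets form a connected
unramified covering, whose monodromy is the action on $\cC$ by conjugation.
A fibre of the $\CC^*$-bundle $\CC^3\setminus\hat B\to\PP^2\setminus B$ represents
a central element. So the covering descends to a connected covering
$$
T\to\PP^2\setminus B
$$
with fibre $\cC$.

Let $Y\to\PP^2$ be the minimal embedded resolution of the non-simple singular
points of $B$. Let $E$ be its exceptional divisor and $B_Y$ the proper transform
of $B$. The curve $B_Y$ has only simple singular points, it meets $E$
transversally, and
$$
(B_Y^2)=d^2-\sum_{p\ {\rm non\mbox{-}simple}}\kappa_p. \eqno(2.1)
$$

A non-singular point of $B_Y$ has a bidisc neighbourhood in which $B_Y$ is given
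by $u=0$, and $E$ is either empty or given by $v=0$. The loop around $u=0$ is
central in the fundamental group of the complement of $B_Y\cup E$ in the bidisc.
Lift it by a section of the $\CC^*$-bundle over the whole bidisc. This gives a
meridian at every base point, and near $B_Y$ the result does not depend on the
choices. We obtain a {\it canonical section} of $T$ over
$N\setminus(B_Y\cup E)$, where $N$ is a sufficiently thin neighbourhood of
$B_Y\setminus\Sing B_Y$ in $Y\setminus\Sing B_Y$.

\pt{2.2}{The surface $X$ and the curve $R$}
At a simple point $p$ a local section of the $\CC^*$-bundle gives a homomorphism
$\rho_p:W_p\to Q$, defined up to conjugation. The local monodromy of $T$ factors
through $W_p$ at such a point, and through $\ZZ/m$ at a non-singular point of
$B$. So near every point of $Y\setminus E$ the covering $T$ is a disjoint union of
finite coverings. It therefore extends to a normal complex surface
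$X'\to Y\setminus E$ with quotient singularities. Over $U_p$ this surface is
$$
(\BB\times\cC)/W_p , \eqno(2.2)
$$
where $W_p$ acts on $\cC$ by conjugation through $\rho_p$.

The canonical section extends to an open embedding $N\setminus E\to X'$. Gluing
along it, we get a normal surface $X=X'\cup N$ with a map $q:X\to Y$. It is
Hausdorff, because $q$ separates each added point from all other points.

Let $R\subset X$ be the closure of $B_Y\setminus\Sing B_Y\subset N$. Near a
non-zero point of a mirror $\ell\subset\BB$ the canonical section takes the value
$\rho_p(\tau_\ell)$. So the preimage of $R$ in $\BB\times\cC$ is
$\bigcup_\ell\ell\times\{\rho_p(\tau_\ell)\}$. Hence $R$ is a compact irreducible
curve, mapped birationally onto $B_Y$. It is a $\QQ$-Cartier divisor.

\pt{2.3}{The self-intersection number of $R$}
Denote by $e_p$ the number of ordered pairs of mirrors $\ell,\ell'$ of $W_p$ with
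$\rho_p(\tau_\ell)\ne\rho_p(\tau_{\ell'})$. We say that $\rho_p$
{\it separates mirrors} if $e_p=M_p(M_p-1)$.

\begin{lem}\label{L2}
We have
$$
(R^2)=(B_Y^2)-\sum_{p\ {\rm simple}}\frac{m^2e_p}{|W_p|}\ \ge\ \sigma_m .
\eqno(2.3)
$$
Equality holds if and only if every $\rho_p$ separates mirrors.
\end{lem}

\dvo The map $q$ is an embedding on $N$. So $q^*(B_Y)=R+D$, where $D$ is
effective and meets $R$ only over the simple points. By the projection formula
$(R^2)=(B_Y^2)-(R\cdot D)$. The pull-backs of $R$ and $D$ to $\BB\times\cC$ are
$$
m\sum_\ell\ell\times\{\rho_p(\tau_\ell)\}\qquad\mbox{and}\qquad
m\sum_{\ell'}\ \sum_{\gamma\ne\rho_p(\tau_{\ell'})}\ell'\times\{\gamma\}.
$$
Their intersection number is $m^2e_p$. The map from $\BB\times\cC$ to (2.2) has
degree $|W_p|$, so the points over $p$ contribute $m^2e_p/|W_p|$ to $(R\cdot D)$.
It remains to use (2.1) and $e_p\le M_p(M_p-1)$. \edvo

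\section{Proof of the main inequality.}

\pt{3.1}{Finiteness of the set of meridians}
We use the following theorem of Nori \cite{No}.

\medskip
\noindent{\bf Weak Lefschetz theorem.} {\it Let $U\to S$ be a locally
biholomorphic map from a connected complex manifold to a non-singular projective
variety of dimension at least 2. Let $H$ be a non-zero effective divisor on $U$
with compact connected support, such that ${\cal O}_U(H)|_H$ is ample. Let
$S^\circ\subset S$ be a non-empty Zariski open set and $U^\circ$ its preimage.
Then the image of $\pi_1(U^\circ)$ in $\pi_1(S^\circ)$ has finite index.}

\begin{lem}\label{L3}
If $(R^2)>0$, then $\cC$ is finite.
\end{lem}

\dvo The map $q$ is ramified, so we first change the base. Let $Y'\to Y$ be a
sequence of blow-ups over the simple points after which the total transform of
$B$ has simple normal crossings. Put $a=m\prod_p|W_p|$. By Kawamata's covering
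lemma \cite[4.1.12]{La} there are a non-singular projective surface $S$ and a
finite morphism $S\to Y'$ such that the pull-back of every component of this total
transform is divisible by $a$. Let $\psi:S\to Y$ be the composition, and let
$S^\circ$ be the preimage of $\PP^2\setminus B$.

The order of the monodromy of $T$ around $B_Y$, and around any exceptional curve
of $Y'\to Y$, divides $a$. So the pull-back of $T$ to $S^\circ$ extends to an
unramified covering of $S\setminus\psi^{-1}(E)$. Glue $\psi^{-1}(N)$ to it along
the canonical section. We obtain a complex manifold $X_S$, a locally
biholomorphic map $X_S\to S$, and a proper surjective map $h:X_S\to X$. The map
$h$ is finite except over the points lying above $\Sing B_Y$.

The $\QQ$-divisor $h^*(R)$ has compact support. Its degree is positive on the
components of the support which dominate $R$. It is zero on the remaining
components $A_i$, which are contracted by $h$. The intersection matrix of the
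$A_i$ is negative definite. So there is an effective divisor $A$, supported on
them, with $(A\cdot A_i)<0$ for all $i$. For sufficiently large and divisible $b$
the divisor $b\,h^*(R)-A$ is integral and effective, and has positive degree on
each of its components. Let $H$ be a connected component of this divisor, and let
$U$ be the component of $X_S$ containing $H$.

By Nori's theorem the image of $\pi_1(U^\circ)$ has finite index in
$\pi_1(S^\circ)$. The image of $\pi_1(S^\circ)$ has finite index in
$\pi_1(\PP^2\setminus B)$, as for any dominant morphism of non-singular varieties.
Since the map $U^\circ\to\PP^2\setminus B$ factors through $T$, the covering $T$ is
finite. \edvo

\pt{3.2}{Finiteness of the group}
The next statement is Dietzmann's lemma.

\begin{lem}\label{L4}
If $\cC=\{\gamma_1,\dots,\gamma_M\}$ is finite, then $|Q|\le m^M$.
\end{lem}

\dvo Write an element of $Q$ as a shortest product of elements of $\cC$, and
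among such products take the lexicographically first. A pair of neighbours
$\gamma_i\gamma_j$ with $i>j$ could be replaced by
$\gamma_j(\gamma_j^{-1}\gamma_i\gamma_j)$. So the product has the form
$\gamma_1^{a_1}\cdots\gamma_M^{a_M}$, and $0\le a_i<m$. \edvo

\pt{3.3}{Application of the Hodge index theorem}
Let $\cC$ be finite. Then $X$ is an open subset of the normalization $\bar X$ of
$Y$ in the covering $T$, and $\bar X$ is projective. Let $L$ be the pull-back to
$\bar X$ of a line in $\PP^2$. We have $(L^2)=|\cC|$ and $(L\cdot R)=d$. The Hodge
index theorem, applied on a resolution of $\bar X$, gives
$$
|\cC|\cdot(R^2)\le d^2 . \eqno(3.1)
$$
Equality holds if and only if $R$ and $L$ are numerically proportional.

Now let $\sigma_m>0$, and take $Q=G_m$. By Lemmas \ref{L2}, \ref{L3} and \ref{L4}
this group is finite. Inequality (1) follows from (2.3) and (3.1).
Theorem \ref{T2} is proved. \edvo

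\section{The case of equality.}

\pt{4.1}{Reflection groups}
Let $W\subset GL(V)$ be a finite reflection group. We use three standard facts,
see \cite{LT}.

(a) The ring of invariants of $W$ is a polynomial ring.

(b) The stabilizer $W_v$ of a vector $v$ is generated by the reflections whose
mirrors contain $v$.

(c) Take an orbit of mirrors whose pointwise stabilizers have order $e$. The
product of their equations is a semi-invariant. Its character has order $e$ and
is trivial on the reflections in all other mirrors.

Suppose that $W$ is generated by one conjugacy class of reflections of order $m$.
By (c) it has only one orbit of mirrors, and $e=m$. If, moreover, $V^W=0$, then
$W$ is irreducible, and so it is of type $m$.

Put $V_v=V/V^{W_v}$. Near the image of $v$ the space $V/W$ is the product
$V^{W_v}\times(V_v/W_v)$, and the stratum is $V^{W_v}\times0$. A map $F$ is
transversal to this stratum if and only if its component $F_v$ with values in
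$V_v/W_v$ is a submersion.

\pt{4.2}{The curves $B_F$ are extremal}
Let $W$ be of type $m$ and let $F$ be admissible. Let $x\ne0$, and let $F(x)$ be
the image of $v$. By homogeneity $F_v$ vanishes along the line through $x$. So
$F_v$ remains a submersion on a plane transversal to this line, and
$\dim V_v\le2$. It follows that $\Delta(F)$ is a reduced form, and that every
singular point of $B_F$ is $m$-simple, with $W_p=W_v\subset W$. Consider
$$
Z_F=\{(x,v)\in\CC^3\times V:\ f_i(v)=F_i(x),\ i=1,\dots,r\}.
$$
It is a quasi-homogeneous complete intersection of dimension 3, and
$Z_F/W=\CC^3$. Since the maps $F_v$ are submersions, $Z_F$ and its section by any
mirror are non-singular outside the origin.

By Hamm's theorem \cite{H} the link of an isolated complete intersection
singularity of dimension $j$ is $(j-2)$-connected. Hence the section by a mirror is
irreducible, and so is its image $\hat B_F$. Also, $Z_F\setminus0$ is simply
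connected. It is a Galois covering of $\CC^3\setminus0$ with group $W$, ramified
with index $m$ over $\hat B_F$. Therefore $G_m\simeq W$.

Take $Q=G_m$ in $\S2$. The homomorphisms $\rho_p$ are injective, so
$(R^2)=\sigma_m$. Let $\gamma\in\cC$, and let $\alpha$ be the equation of its
mirror. The surface $\bar X$ is the quotient of $Z_F\setminus0$ by $\CC^*$ and by
the centralizer of $\gamma$. A suitable power of $\alpha$ is invariant under this
centralizer. It defines a section of a multiple of $L$ whose zero set is $R$. So
$R$ is a positive multiple of $L$, and (3.1) gives $M\sigma_m=d^2$.

\pt{4.3}{Equations of the ramification divisors}
Conversely, let $\sigma_m>0$ and $M\sigma_m=d^2$. Take $Q=G=G_m$. Then (2.3) and
(3.1) are equalities. So every $\rho_p$ separates mirrors, and $R$ is numerically
proportional to $L$. If $E$ were not empty, $R$ would meet a curve on which $L$
has degree zero. Hence all singular points are simple, and $Y=\PP^2$.

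Let $Z\to\CC^3$ be the finite normal Galois covering with group $G$. Its
ramification index over $\hat B$ is $m$, because $G$ maps onto $\ZZ/m$. The action
of $\CC^*$ lifts to $Z$ after passing to a finite covering of $\CC^*$. So the ring
of regular functions on $Z$ has a $G$-invariant grading $A=\bigoplus A_t$ by
non-negative rational numbers. Here $A_0=\CC$, and $A^G$ is the polynomial ring
with its usual grading.

Let $Z^\circ$ be the preimage of $\CC^3\setminus(\Sing\hat B\cup0)$. It is
non-singular, and by the definition of $G$ it is simply connected. For
$\gamma\in\cC$ let $R_\gamma\subset Z$ be the sum of those components of the
ramification divisor whose meridian is $\gamma$. The pull-back of $\hat B$ is
$m\sum R_\gamma$. Dividing by $\CC^*$ and by the centralizer of $\gamma$, we get a
morphism $Z\setminus0\to\bar X$, under which $R$ pulls back to $mR_\gamma$.

\begin{lem}\label{L5}
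There are $k>0$ and functions $s_\gamma\in A_k$ such that $R_\gamma$ is the
divisor of $s_\gamma$. The element $\gamma$ multiplies $s_\gamma$ by a primitive
$m$-th root of unity, and $s-\gamma s\in\CC s_\gamma$ for all $s\in A_k$.
\end{lem}

\dvo The simply connected variety $Z^\circ$ dominates the non-singular locus of
$\bar X$. So a resolution of $\bar X$ has finite fundamental group, and its
numerically trivial divisor classes are torsion. Hence $aR$ is linearly equivalent
to $bL$ for some positive integers $a,b$. This gives a homogeneous function on $Z$
with divisor $amR_\gamma$.

Extracting a root of degree $am$ from this function defines an unramified covering
of $Z^\circ$, which must be trivial. So the root $s_\gamma$ is a regular function
on $Z^\circ$, and by normality on $Z$. It is homogeneous, since its power is. The
units of $A$ are constants, so $G$ permutes the lines $\CC s_\gamma$ transitively.
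In particular, all $s_\gamma$ have the same degree $k$.

At a general point of $R_\gamma$ the element $\gamma$ acts as a reflection of order
$m$, and $s_\gamma$ is a local equation of its mirror. This gives the second
assertion. For $s\in A_k$ the function $s-\gamma s$ vanishes on $R_\gamma$. So
$(s-\gamma s)/s_\gamma$ is regular of degree zero, i.e. constant. \edvo

\pt{4.4}{The reflection group}
Let $V^*\subset A_k$ be the span of the $s_\gamma$. Let $s:Z\to V$ be the
corresponding equivariant map, and $W$ the image of $G$ in $GL(V)$. By Lemma
\ref{L5} each $\gamma$ acts on $V$ as a reflection of order $m$ with mirror
$s_\gamma=0$. These mirrors are distinct, and their intersection is zero. By 4.1
the group $W$ is of type $m$ and has no other mirrors.

The fibre of the $\CC^*$-bundle acts on $A_k$ as the scalar $e^{\pm2\pi ik}$. So
this scalar lies in $W$, and all $kd_i$ are integers. The functions
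$F_i=f_i\circ s$ lie in $A^G$. They are therefore forms on $\CC^3$ of degrees
$kd_i$. Moreover, $\Delta(F)=\prod s_\gamma^m$ up to a constant, and this is a
reduced equation of $B$.

\pt{4.5}{Admissibility of $F$}
Outside $\hat B$ there is nothing to prove. Let $x\in\hat B\setminus0$ lie over
$p\in B$. If $p$ is non-singular, put $W_p=\ZZ/m$ and let $\BB$ be a disc. In all
cases $x$ has a neighbourhood $(\BB/W_p)\times\DD$, where $\DD$ is a polydisc.
The map $\BB\times\DD\to\CC^3$ lifts to a $\rho_p$-equivariant map to $Z$, which is
unramified in codimension one. We regard the $s_\gamma$ as functions on
$\BB\times\DD$.

Since $\rho_p$ separates mirrors, the function $s_\gamma$ with
$\gamma=\rho_p(\tau_\ell)$ has divisor $\ell\times\DD$. The other $s_\gamma$ have no
zeros. Put $v=s(0,0)$. By 4.1(b) the group $W_v$ is the image of $W_p$, and $V_v^*$
is spanned by the functions $s_{\rho_p(\tau_\ell)}$.

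Taking the linear part along $\BB$ at the origin gives an equivariant surjection
$V_v^*\to T_0^*\BB$, which sends $s_{\rho_p(\tau_\ell)}$ to an equation of $\ell$.
Let $u$ lie in its kernel. Then $u-\tau_\ell u$ lies in the kernel and is a
multiple of $s_{\rho_p(\tau_\ell)}$, so it is zero. Thus $u$ is invariant under
$W_v$, and hence $u=0$.

Consequently, $\BB\times\DD\to V_v\times\DD$ is an equivariant local isomorphism,
and $W_p\simeq W_v$. Passing to the quotients, we see that $F_v$ is a submersion at
$x$. Theorem \ref{T3} is proved. \edvo

\section{The boundary case $\sigma_m=0$.}

In this section we prove Theorem \ref{T4}. For a finite quotient $Q$ of
$\bar G=\bar G_m$ denote by $Z_Q\to\PP^2$ the normal Galois covering with group
$Q$. It has quotient singularities. We say that a statement holds
{\it for large $Q$} if it holds for all finite quotients dominating some fixed one.

\pt{5.1}{The ramification curves}
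By Lemma \ref{L4} the number $|\cC|$ tends to infinity with $|Q|$. By (2.3) the
number $(R^2)$ is non-negative and takes finitely many values. So (3.1) shows that
$(R^2)=0$ for large $Q$. Then every $\rho_p$ separates mirrors, and hence
$\ker\rho_p$ is central in $W_p$.

An irreducible nodal curve has $\sigma_m=d^2-2n>0$. So there is a point $p_0$ with
non-abelian $W_{p_0}$. The centre of this group consists of scalars. Hence the
meridians have order $m$ in $Q$. It follows that for large $Q$ and any $Q'$
dominating it, the map $Z_{Q'}\to Z_Q$ is unramified in codimension one.

We call the irreducible components of the preimage of $B$ in $Z_Q$
{\it ramification curves}. They are all conjugate under $Q$. Near a point over $p$
the surface $Z_Q$ is $\BB/\ker\rho_p$, and different mirrors in $\BB$ give curves
with different meridians. This has two consequences.

First, the ramification curves with a given meridian are disjoint. Their sum,
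multiplied by $m$, is the pull-back of $R$. So $(C^2)=0$ for every ramification
curve $C$.

Second, the components of the preimage of $C$ in $Z_{Q'}$ are disjoint. Their number
tends to infinity with $|Q'|$, since the number of meridians does.

\pt{5.2}{Fibrations}
We use a theorem of Totaro \cite[Theorem 2.1]{Tot}. Suppose that three pairwise
disjoint connected effective divisors on a non-singular projective variety have
proportional classes in rational cohomology. Then they are rational multiples of
fibres of a morphism onto a non-singular curve with connected fibres.

\begin{lem}\label{L6}
For large $Q$ every ramification curve $C$ is the support of a fibre of a morphism
$\varphi_C:Z_Q\to E_C$ with connected fibres onto a curve of positive genus.
\end{lem}

\dvo By 5.1, for large $Q$ there are three disjoint ramification curves of square
zero. Their pull-backs to a resolution of $Z_Q$ are numerically proportional by the
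Hodge index theorem, so Totaro's theorem applies. The exceptional curves have zero
intersection with these pull-backs. Hence they lie in fibres, and the fibration
descends to $Z_Q$. By conjugation we get $\varphi_C$ for every $C$.

Fix such a $Q$. Let $Q'$ dominate $Q$, and let $C'\subset Z_{Q'}$ lie over $C$. Then
$\varphi_{C'}$ is given by the Stein factorization of $Z_{Q'}\to E_C$. The map
$E_{C'}\to E_C$ is a Galois covering, and by 5.1 its degree tends to infinity with
$|Q'|$. Each of its ramification indices divides the multiplicity of some component
of a fibre of $\varphi_C$, because $Z_{Q'}\to Z_Q$ is unramified in codimension one.
So these indices are bounded. A finite subgroup of $PGL(2,\CC)$ whose point
stabilizers on $\PP^1$ have bounded order has bounded order itself. Thus $E_{C'}$ is
not rational for large $Q'$. \edvo

By 1-forms on $Z_Q$ we mean holomorphic 1-forms on a resolution. Let $\gamma$ be the
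meridian of $C$. Then for every 1-form $\omega$
$$
\omega-\gamma^*\omega\in\varphi_C^*H^0(E_C,\Omega^1). \eqno(5.1)
$$
Indeed, the form $\eta=\omega-\gamma^*\omega$ restricts to zero on $C$, which is fixed
by $\gamma$ pointwise. It also restricts to zero on the exceptional curves, which are
rational. So the integral of $i\eta\wedge\bar\eta$ over one fibre is zero. Then it is
zero over every fibre, and $\eta$ comes from the base.

\begin{lem}\label{L7}
For large $Q$ the curves $E_C$ are elliptic, the morphisms $\varphi_C$ have no
multiple fibres, the surface $Z_Q$ is non-singular, and $C$ is a non-singular
fibre of $\varphi_C$.
\end{lem}

\dvo The group $W_{p_0}$ has mirrors $\ell,\ell'$ with $\tau_\ell(\ell')\ne\ell'$. So
there are ramification curves $C$ and $C'$ such that $C'$ and $\gamma(C')$ are distinct
and meet, where $\gamma$ is the meridian of $C$. Then the fibrations $\varphi_{C'}$ and
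$\varphi_{C'}\circ\gamma$ are different.

Suppose that the genus of $E_{C'}$ is at least 2. Take two non-zero 1-forms $\omega$ and
$h\omega$ coming from $E_{C'}$, with $h$ a non-constant function. By (5.1)
$$
0=(\omega-\gamma^*\omega)\wedge(h\omega-\gamma^*(h\omega))
=(h-\gamma^*h)\,\omega\wedge\gamma^*\omega .
$$
Both factors on the right are non-zero, since the two fibrations are different. This
contradiction shows that all $E_C$ are elliptic for large $Q$.

Suppose that a fibre of $\varphi_C$ is divisible by $e>1$. There is a Galois covering
$E'\to E_C$ branched only over the corresponding point, with index $e$; one can take
the Heisenberg group over $\ZZ/e$ as its group. The genus of $E'$ is at least 2. The
normalization of $Z_Q\times_{E_C}E'$ is irreducible and is unramified over $Z_Q$ in
codimension one. So it is dominated by some $Z_{Q'}$. The base of the corresponding
fibration of $Z_{Q'}$ is elliptic and dominates $E'$, which is impossible.

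In particular, $C$ is a reduced fibre. In a chart $\BB\to Z_Q$ a local parameter on
$E_C$ therefore gives a function whose divisor is the mirror corresponding to $C$.
This function is invariant under $\ker\rho_p$, and so is its linear part. Applying
this to two different mirrors, we get $\ker\rho_p=1$. So $Z_Q$ and $C$ are
non-singular. \edvo

\pt{5.3}{The crystallographic group}
Fix a large $Q$ and put $Z=Z_Q$. Since $Z$ is non-singular,
$\pi_1(Z)=\ker(\bar G\to Q)$. The group $\bar G$ acts on the universal covering
$\tilde Z$ with quotient $\PP^2$.

Let $\omega_C$ be the pull-back of a non-zero holomorphic 1-form on $E_C$. The meridian
$\gamma$ of $C$ preserves the fibration $\varphi_C$ and fixes the non-singular fibre $C$
pointwise. So it multiplies $\omega_C$ by a primitive $m$-th root of unity. As $E_C$ is
elliptic, $m\in\{2,3,4,6\}$.

Let $V^*$ be the span of all $\omega_C$. By (5.1) the meridians act on $V$ as
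reflections. By 4.1 they generate an irreducible group $W$. Integration gives a map
$\Phi:\tilde Z\to V$, equivariant for an affine action of $\bar G$ with linear part $W$.
Denote by $\Gamma$ the image of $\bar G$ in the affine group, and by $K$ the kernel.

The group $\pi_1(Z)$ acts on $V$ through a group of translations $\Lambda$. It is
discrete, because the periods of each $\omega_C$ lie in a lattice. It spans $V$ over
$\RR$, because a holomorphic 1-form with purely imaginary periods is zero. A meridian has
a fixed point on $\tilde Z$, so it acts on $V$ as an affine reflection. Thus $\Gamma$ is an
irreducible complex crystallographic reflection group.

\pt{5.4}{The kernel}
For a fibration of a surface without multiple fibres and with a non-singular fibre $C$,
the sequence
$$
\pi_1(C)\to\pi_1(Z)\to\pi_1(E_C)\to1
$$
is exact \cite{X}. So each component of the preimage of $C$ in $\tilde Z$ is a whole
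level set of the function $\int\omega_C$. This function factors through $\Phi$. Hence
$K$ preserves every such component and commutes with its meridian. Thus $K$ is central.
It is finitely generated, since $\bar G$ is finitely generated and $\Gamma$ is finitely
presented.

Consider the exact sequence
$$
H^1(\bar G,\RR)\to{\rm Hom}(K,\RR)\to H^2(\Gamma,\RR)\to H^2(\bar G,\RR).
$$
The first term is zero, because $\bar G$ is generated by elements of finite order. The
third term is the space of $W$-invariant real alternating forms on $V$. A non-zero
invariant complex bilinear alternating form would be non-degenerate, by irreducibility.
This would force $W\subset SL(V)$, which is false. So $H^2(\Gamma,\RR)$ is spanned by the
K\"ahler form of the invariant Hermitian metric. Its pull-back under the non-constant
holomorphic map $Z\to V/\Lambda$ is non-zero in $H^2(Z,\RR)$. Hence the last arrow is
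injective, ${\rm Hom}(K,\RR)=0$, and $K$ is finite. Theorem \ref{T4} is proved. \edvo

\section{Applications.}

\pt{6.1}{Proof of Theorem \ref{T1}}
By Lemma \ref{L1} we have $\sigma_2\ge d^2-2\mu$. So (i) follows from Theorem \ref{T2}.
In case (ii) the group is infinite, hence $\sigma_2=0=d^2-2\mu$. By Lemma \ref{L1} all
singular points are of type $A_k$, and Theorem \ref{T4} applies.

For (iii) we use the classical example of Zariski and Chisini. Let $B$ be the curve dual
to a non-singular cubic. It has degree 6 and nine cusps, so $\mu=18$. The ordered triples
of collinear points of the cubic form an abelian surface. It is a Galois covering of the
dual plane with group $S_3$, ramified with index 2 over $B$. Hence
$\bar G_2\simeq\ZZ^4\rtimes S_3$.

The preimage of $B$ under a general morphism $\PP^2\to\PP^2$ given by forms of degree $k$
has degree $6k$. Its singular points are $9k^2$ cusps, so it is irreducible and
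$\mu=d^2/2$. Its group $\bar G_2$ maps onto a subgroup of finite index in
$\ZZ^4\rtimes S_3$. So it has arbitrarily large finite quotients. \edvo

\pt{6.2}{Cuspidal curves and braid groups}
Theorem \ref{T2} and (1.1) give the following.

\begin{cor}\label{C1}
Let the singular points of an irreducible curve $B$ be $n$ nodes and $c$ ordinary cusps,
and let $2\le m\le6$. If (2) holds, then $G_m$ is finite.
\end{cor}

Let $B$ be the branch curve of a generic projection of a non-singular surface of degree
$N\ge3$ in $\PP^3$. Then
$$
d=N(N-1),\qquad c=d(N-2),\qquad 2n=d(N-2)(N-3).
$$
Hence for $m\le6$
$$
\sigma_m=\frac d2\,\bigl(4-(m-2)(N-2)\bigr).
$$
By Zariski's hyperplane section theorem $\pi_1(\CC^3\setminus\hat B)$ is the fundamental
group of the complement of $B$ in a generic affine chart. By Moishezon \cite{M} the latter
group is $Br_N$, and its standard generators are meridians. Thus the quotient of $Br_N$ by
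the $m$-th powers of these generators is finite whenever $(m-2)(N-2)<4$.

For $(N,m)=(6,3)$, $(4,4)$, $(3,6)$ we have $\sigma_m=0$, and the quotient is infinite
\cite{Co}. Together with 6.1 this shows that equality cannot be allowed in (2) for
$m=2,3,4,6$.

\pt{6.3}{A bound for the degree of a covering}
The next statement applies, in particular, to the generic coverings with
A-D-E-singularities of \cite{KK} whose discriminant curve is irreducible.

\begin{cor}\label{C2}
Let $f:S\to\PP^2$ be a finite covering of degree $N\ge3$ by an irreducible normal surface.
Let its branch curve $B$ be irreducible, and let a meridian act on the sheets as a
transposition. Then
$$
\mu\ \ge\ \frac{d^2}{2}-\frac{d^2}{N(N-1)} . \eqno(6.1)
$$
Equality holds if and only if $f$ is given by an equation
$$
z^N+F_2z^{N-2}+\dots+F_N=0,\qquad\deg F_i=ki,
$$
where $(F_2,\dots,F_N)$ is admissible for the group $S_N$.
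\end{cor}

\dvo We may assume that $\mu<d^2/2$. The monodromy group is transitive and generated by
transpositions, so it is $S_N$. Hence $M\ge N(N-1)/2$, and (6.1) follows from
Theorem \ref{T1}(i).

Suppose that equality holds. Then $M\sigma_2=d^2$, and the meridians in $G_2$ correspond
bijectively to the transpositions. So the relations $\tau\tau'\tau=\tau''$ between
transpositions hold also in $G_2$. Together with $\tau^2=1$ they define $S_N$. Thus
$W\simeq G_2\simeq S_N$, and transpositions act on $V$ as reflections. This means that $V$
is the standard representation. Its basic invariants are the elementary symmetric
functions of degrees $2,\dots,N$. Dividing $Z_F$ by $S_{N-1}$ gives the stated equation.

Conversely, for such an equation $B=B_F$ has only nodes and cusps. So
$\sigma_2=d^2-2\mu$, and equality follows from Theorem \ref{T3}. \edvo

\pt{6.4}{Uniqueness of a generic covering}
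Recall from \cite[2.1]{KK} the local monodromy of a generic covering with
A-D-E-singularities. Over a singular point of $B$ it is generated by one transposition,
or by two non-commuting transpositions, or by two disjoint transpositions. The last case
occurs only over a node.

\begin{cor}\label{C3}
Let $B$ be an irreducible curve with $\sigma_2\ge0$, for example with $\mu\le d^2/2$. Let
$f_1$ and $f_2$ be generic coverings with A-D-E-singularities and discriminant curve $B$,
of degrees $N_1\ge N_2\ge3$. If $N_1\ge5$, then $f_1$ and $f_2$ are equivalent.
\end{cor}

\dvo Let $Q$ be the image of $\bar G_2$ in $S_{N_1}\times S_{N_2}$. If
$Q\cap(S_{N_1}\times1)$ is trivial, then $Q$ is the graph of an isomorphism preserving
transpositions, and the coverings are equivalent. Otherwise this intersection contains the
alternating group. Then $\cC$ consists of all pairs of transpositions.

For $\gamma\in\cC$ let $R_\gamma\subset Z_Q$ be the sum of the ramification curves with
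meridian $\gamma$. It is proportional to the pull-back of the irreducible curve $R$, and
$(R^2)\ge0$. So $R_\gamma$ is nef.

Join $\gamma=(\tau_1,\tau_2)$ to $\gamma'=(\tau_1',\tau_2')$ if $\tau_1,\tau_1'$ are disjoint
and $\tau_2,\tau_2'$ do not commute. In this case $R_\gamma$ and $R_{\gamma'}$ do not meet:
a common point would lie over a node, where the local group is abelian. By the Hodge index
theorem $R_\gamma$ and $R_{\gamma'}$ are numerically proportional and have square zero.

The resulting graph on $\cC$ is the tensor product of two graphs. The first is connected
because $N_1\ge5$. The second is connected and contains a triangle. So the product is
connected. Therefore $\sum R_\gamma$ has square zero. But this sum is half the pull-back of
$B$, which is ample. This is a contradiction. \edvo

\end{document}
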